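\documentclass[10pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\di}{\mathrm d}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diver}{\mathrm{div}}
\newcommand{\G}{\mathcal G}
\newcommand{\MM}{\mathcal M}

\begin{document}

\title{\textbf{The critical dimension for the conjecture of De Giorgi\\ under non-negative Ricci curvature}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the sharp dimension and the sharp exponent of volume growth for the conjecture of De Giorgi on complete manifolds with non-negative Ricci curvature. For every nonlinearity, a bounded solution of $-\Delta u=f(u)$ which is monotone along a Killing field splits the manifold if the volume growth is at most cubic, in particular in dimension at most three. In dimension four this fails for the Allen--Cahn equation, for any exponent larger than three. It fails even on products $N^3\times\R$, where $N^3$ is an arbitrarily small perturbation of Euclidean space. The same products carry non-trivial Lipschitz epigraphs solving Serrin's overdetermined problem. We also construct three-manifolds of positive Ricci curvature with non-constant harmonic functions of linear growth, non-constant entire minimal graphs, or stable solutions of the Bernoulli problem.
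\end{abstract}

\section*{Introduction and main results}

Let $M$ be a complete Riemannian manifold of dimension $m$ with $\Ric\ge0$. Farina, Mari and Valdinoci \cite{FMV} showed that a non-constant stable solution of $-\Delta u=f(u)$ forces $M$ to split off a line, and depends on that line only, provided that either $M$ is parabolic and $\nabla u$ is bounded, or
\begin{equation}\label{growth}
\int_{B_R}|\nabla u|^2\,\di x=o(R^2\log R)\qquad\text{as }R\to+\infty .
\end{equation}
They used this to study a Riemannian form of the conjecture of De Giorgi, in which $u$ is monotone along a Killing field, and the corresponding overdetermined problems. In Euclidean space such growth assumptions are now known to be unnecessary in a wide range of dimensions. It is natural to ask how much of this rigidity is due to the sign of the Ricci curvature alone. We answer this question for the conjecture of De Giorgi: the critical dimension is three, and not eight. We also show that the Euclidean theorems are destroyed by arbitrarily small perturbations of the metric that keep $\Ric\geq0$.

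For $\alpha\in(0,1]$, let $\G_\alpha$ be the family of smooth complete manifolds $N=(\R^3,g)$ of bounded geometry such that
$$
\Ric>0\quad\text{everywhere},\qquad C^{-1}R^{2+\alpha}\le\vol(B_R)\le CR^{2+\alpha}\quad\text{for }R\ge1
$$
and some $C>0$. We say that $N\in\G_1$ \emph{can be chosen almost flat} if, for any given $k$ and $\theta>0$, one can further require $\|g-g_{\rm can}\|_{C^k(\R^3)}<\theta$.

We begin with the splitting problem. Harmonic functions are stable solutions with $f\equiv0$. Our first result thus shows that parabolicity cannot be dropped in \cite{FMV}, and the exponent $2$ in \eqref{growth} cannot be raised, already in dimension three.

\begin{theorem}\label{teo_harm}
Let $\alpha\in(0,1]$.
\begin{itemize}
\item[(i)] Some $N\in\G_\alpha$ carries a harmonic function $u$ with $\frac12\le|\nabla u|\le1$.
\item[(ii)] Some $N\in\G_\alpha$ carries a non-constant entire solution of the minimal surface equation with bounded gradient.
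\end{itemize}
If $\alpha=1$, in both cases $N$ can be chosen almost flat.
\end{theorem}

\begin{remark}
When $\Ric\ge0$, a non-constant harmonic function of linear growth splits the tangent cones at infinity \cite{CCM}. Kasue and Washio \cite{KW} showed that it need not split the manifold if $m\ge4$, and \cite{CGMR} obtained the analogous examples for minimal graphs, again over bases of dimension at least four. Over surfaces there is rigidity in both problems \cite{FMV,Ros}. To our knowledge, dimension three was undecided. For rigidity results under further assumptions, see \cite{DJX,CMMR}.
\end{remark}

We now turn to the conjecture of De Giorgi \cite{DG}. The positive part of the answer extends the theorems of \cite{AC,AAC} from $\R^3$ to manifolds, with no assumption on the energy.

\begin{theorem}\label{teo_pos}
Let $M$ be a complete manifold with $\Ric\ge0$. Suppose that $m\le3$ or, more generally, that
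\begin{equation}\label{cubic}
\vol(B_R)=o(R^3\log R)\qquad\text{as }R\to+\infty.
\end{equation}
Let $f\in C^1(\R)$ have locally H\"older continuous derivative, and let $u$ be a bounded solution of $-\Delta u=f(u)$ with $\langle\nabla u,X\rangle>0$ for some Killing field $X$. Then $M$ is a Riemannian product $N\times\R$, and $u$ depends only on the second factor.
\end{theorem}

Our main result is that this is as far as one can go, even for the Allen--Cahn equation, a parallel Killing field, and minimizing solutions with limits $\pm1$.

\begin{theorem}\label{teo_neg}
For every $\alpha\in(0,1]$ there exist $N\in\G_\alpha$ and a smooth function $u:N\times\R\to(-1,1)$ such that, in the product metric,
$$
-\Delta u=u-u^3,\qquad \partial_tu>0,\qquad\lim_{t\to\pm\infty}u(\cdot,t)=\pm1,
$$
and no level set of $u$ is totally geodesic. The function $u$ minimizes the energy under compactly supported variations, and $\int_{B_R}|\nabla u|^2\di x=O(R^{2+\alpha})$. If $\alpha=1$, $N$ can be chosen almost flat.
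\end{theorem}

Taking products with flat tori, we obtain the following classification.

\begin{corollary}\label{cor}
Let $m\ge2$ and $\kappa\ge1$. The conclusion of Theorem \ref{teo_pos} holds for all bounded monotone solutions of $-\Delta u=u-u^3$, on all complete $m$-manifolds with $\Ric\ge0$ and $\vol(B_R)=O(R^\kappa)$, if and only if $\min\{m,\kappa\}\le3$.
\end{corollary}

\begin{remark}
In $\R^m$ the conjecture was proved in \cite{GG} for $m=2$, in \cite{AC} for $m=3$, and in \cite{Sav} for $m\le8$ when the limits are $\pm1$. The last assumption has recently been removed for $m=4$ in \cite{CFFFS,LLW}, and for $m\le8$ in the preprint \cite{OAI}. Counterexamples exist for $m\ge9$ \cite{dPKW}. As in \cite{dPKW}, our solution is concentrated near an entire minimal graph. Here the graph has bounded slope, which may be taken as small as we wish.
\end{remark}

The same phenomenon occurs for the overdetermined problems raised in \cite{BCN}. For the Allen--Cahn nonlinearity, a globally Lipschitz epigraph of $\R^m$ that supports a bounded positive solution with constant Neumann datum is a half-space. This is proved in \cite{FV} for $m\le3$ and in \cite{WW} for all $m$. Theorem 10 of \cite{FMV} extends the case $m=3$ to manifolds. There is no such extension in dimension four.

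\begin{theorem}\label{teo_epi}
For every $\alpha\in(0,1]$ there exist $N\in\G_\alpha$, the epigraph $\Omega\subset N\times\R$ of a smooth, globally Lipschitz function on $N$, and $u\in C^\infty(\overline\Omega)$ such that
$$
\left\{\begin{array}{ll}
-\Delta u=u-u^3,\quad 0<u<1,\quad\partial_tu>0&\quad\text{on }\Omega,\\[0.1cm]
u=0,\quad|\nabla u|=1/\sqrt2&\quad\text{on }\partial\Omega,
\end{array}\right.
$$
and $\partial\Omega$ is not totally geodesic. If $\alpha=1$, $N$ can be chosen almost flat.
\end{theorem}

For solutions that are stable and of linear growth, rigidity is lost one dimension earlier.

\begin{theorem}\label{teo_bern}
There exist $N\in\G_1$, which can be chosen almost flat, a smooth domain $\Omega\subset N$ diffeomorphic to a half-space, and $u\in C^\infty(\overline\Omega)$ such that
$$
\Delta u=0,\quad u>0,\quad 0<|\nabla u|<1\quad\text{on }\Omega,\qquad u=0,\quad|\nabla u|=1\quad\text{on }\partial\Omega.
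$$
Moreover, $u$ is stable in the sense of \cite{CJK}: if $n$ is the unit normal, then
\begin{equation}\label{stabbern}
-\int_{\partial\Omega}\nabla\di u(n,n)\,\phi^2\le\int_\Omega|\nabla\phi|^2\qquad\text{for every }\phi\in C^\infty_c(N).
\end{equation}
\end{theorem}

\begin{remark}
In flat $\R^3$, stable solutions of this problem are one-dimensional \cite{CFFS}. Moreover, a complete three-manifold with $\Ric>0$ contains no complete two-sided stable minimal surface \cite{SY}. Theorem \ref{teo_bern} shows that the latter result has no analogue for the Bernoulli problem. Our examples have some negative sectional curvatures, and we do not determine the critical dimensions under non-negative sectional curvature.
\end{remark}

All of the examples come from one construction. Kasue and Washio warp a line by a bounded superharmonic function on its cross-section. This needs a non-parabolic cross-section, and hence $m\ge4$. We start from $S\times\R$, where $S$ is a positively curved surface, and use a function which is superharmonic on the \emph{whole} of $S\times\R$. The warping then varies along the line, and we compensate by a conformal change of $S$. The same compensation makes the Ricci curvature positive and keeps a linear function exactly harmonic, or its graph exactly minimal.

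\section*{Setting and notation}

Manifolds are smooth, connected and without boundary, and $B_R$ is the ball centered at a fixed origin $o$. A solution of $-\Delta u=f(u)$ is \emph{stable} if
$$
Q(\phi)=\int_M\big(|\nabla\phi|^2-f'(u)\phi^2\big)\di x\ge0\qquad\text{for every }\phi\in C_c^\infty(M).
$$
We write $f=-W'$. For the Allen--Cahn equation we take $W(u)=\frac14(1-u^2)^2$, and we let $q(\tau)=\tanh(\tau/\sqrt2)$, so that $q''=W'(q)$.

We shall use the following facts, in which $M$ is complete with $\Ric\ge0$ and $u\in C^3(M)$ solves $-\Delta u=f(u)$.
\begin{itemize}
\item[(A)] \cite[Theorem 1]{FMV}. If $u$ is stable, non-constant and satisfies \eqref{growth}, then $M=N\times\R$ isometrically and $u$ is a strictly monotone function of the second variable. If $M$ is compact, stable solutions are constant.
\item[(B)] \cite{FMV}. If $u$ is bounded, so is $\nabla u$. If $\langle\nabla u,X\rangle>0$ for a Killing field $X$, then $u$ is stable.
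\item[(C)] Modica's estimate \cite{RR}. If $u$ is bounded and $W\ge0$ on $\R$, then $|\nabla u|^2\le2W(u)$.
\end{itemize}

Given $\alpha\in(0,1]$, we fix parameters $\lambda,p,\gamma$ as follows:
\begin{equation}\label{param}
\begin{array}{llll}
\lambda=1,&p=1-\alpha,&\gamma=\alpha/2&\quad\text{if }\alpha<1,\\[0.1cm]
\lambda\in(0,1)\text{ arbitrary},&p=1/3,&\gamma=1/3&\quad\text{if }\alpha=1.
\end{array}
\end{equation}
In both cases $0<\gamma<1-\lambda p$. Let $S$ be the plane with the smooth, complete metric
$$
g_S=\di\rho^2+h(\rho)^2\di\vartheta^2,\qquad h(\rho)=\rho\Big[1-\lambda+\lambda(1+\rho^2)^{-p/2}\Big].
$$
It has bounded geometry, and $h$ is comparable to $\rho^\alpha$ at infinity. In Cartesian coordinates, $g_S-g_{\rm can}=O(\lambda)$ in every $C^k(\R^2)$ as $\lambda\to0$. On $S\times\R$, with coordinate $y$ on the line, set
$$
r=(1+\rho^2+y^2)^{1/2},\qquad\psi=r^{-\gamma},\qquad\omega=r^{-2-\gamma}.
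$$
We denote by $\bar\nabla$ the connection of the product metric $g_S+\di y^2$.

\section*{Two preliminary computations}

We first collect the properties of the model. Let $K$ be the Gaussian curvature of $S$, and let $\mu=\rho h'/h$.

\begin{lemma}\label{lem_model}
We have $1-\lambda p\le\mu\le1$. There are positive constants $c,C_k$ such that, on $S\times\R$,
\begin{equation}\label{model}
K\ge c\,\omega,\qquad-(\Delta_S+\partial_y^2)\psi\ge c\,\omega,\qquad|\bar\nabla\psi|\le\frac{\psi}{r},\qquad|\bar\nabla^k\psi|\le C_k\,\omega\quad(k\ge2).
\end{equation}
Moreover $|\bar\nabla\omega|+|\bar\nabla^2\omega|\le C_2\,\omega$.
\end{lemma}

\begin{proof}
Put $\Lambda=\lambda(1+\rho^2)^{-p/2}\rho/h$, and note that $\lambda(1+\rho^2)^{-p/2}\le\Lambda\le\lambda$. Differentiating $h$ gives
$$
1-\mu=p\Lambda\frac{\rho^2}{1+\rho^2},\qquad K=-\frac{h''}h=p\Lambda\,\frac{3+(1-p)\rho^2}{(1+\rho^2)^2}.
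$$
The bounds on $\mu$ follow. If $\alpha<1$ then $\Lambda=1$, while if $\alpha=1$ then $p=\gamma$. In both cases $K\ge c(1+\rho^2)^{-1-\gamma/2}\ge c\,\omega$.

Next, $\bar\nabla^2(\rho^2/2)=\mu g_S+(1-\mu)\di\rho^2$. Hence $(\Delta_S+\partial_y^2)(r^2/2)=2+\mu$, and
$$
-(\Delta_S+\partial_y^2)\psi=\gamma\,\omega\Big[2+\mu-(2+\gamma)\frac{r^2-1}{r^2}\Big]\ge\gamma(1-\lambda p-\gamma)\,\omega .
$$
All the derivatives of $\mu$ are bounded, and $\bar\nabla\di\rho=(\mu/\rho)(g_S-\di\rho^2)$. Therefore $\bar\nabla^k(r^2)$ is bounded for each $k\ge2$. Since $|\bar\nabla r|\le1$, the remaining estimates follow from the chain rule.
\end{proof}

Observe that $(\psi/r)^2\le\omega$. The next proposition says that, thanks to the slow decay of $K$, positivity of the Ricci curvature of a perturbed product reduces to one scalar inequality.

\begin{proposition}\label{prop_ric}
Fix $c_0,L>0$. Let $P_1,P_2$ be smooth functions on $S\times\R$ such that
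$$
|P_i|\le L\delta,\qquad|\bar\nabla P_i|^2\le L\delta^2\omega,\qquad|\bar\nabla^2P_i|\le L\delta\omega,
$$
and
\begin{equation}\label{scalar}
-\Delta_SP_1-\partial_y^2P_2\ge L^{-1}\delta\omega .
\end{equation}
If $\delta>0$ is small enough, depending on $c_0$, $L$ and $S$, then
$$
g=(c_0+2P_1)\,\di y^2+(1+P_2)\,g_S
$$
defines a manifold in $\G_\alpha$, provided that the higher derivatives of $P_1,P_2$ are bounded.
\end{proposition}

\begin{proof}
Write $g=g_0+k$, where $g_0=c_0\di y^2+g_S$ has connection $\bar\nabla$ and Ricci tensor $Kg_S$. Completeness, bounded geometry and volume growth are inherited from $g_0$, so only $\Ric>0$ has to be proved. The difference of the two connections is the tensor
$$
\Gamma^l_{ij}=\tfrac12g^{ln}\big(\bar\nabla_ik_{jn}+\bar\nabla_jk_{in}-\bar\nabla_nk_{ij}\big),
$$
and
$$
\Ric_{ij}=K(g_S)_{ij}+\bar\nabla_l\Gamma^l_{ij}-\bar\nabla_i\Gamma^l_{lj}+O(|\Gamma|^2).
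$$
Since $\di y^2$ and $g_S$ are parallel, $|\bar\nabla k|^2\le C\delta^2\omega$ and $|\bar\nabla^2k|\le C\delta\omega$. Thus $|\Ric-Kg_S|\le C\delta\omega$, and replacing $g^{ln}$ with $g_0^{ln}$ in $\Gamma$ changes $\Ric$ by $O(\delta^2\omega)$. Up to errors of this size,
$$
\bar\nabla_l\Gamma^l_{yy}=c_0^{-1}\partial_y^2P_1-\Delta_SP_1,\qquad\bar\nabla_y\Gamma^l_{ly}=c_0^{-1}\partial_y^2P_1+\partial_y^2P_2 .
$$
By \eqref{scalar}, $\Ric(\partial_y,\partial_y)\ge\delta\omega/(2L)$ for small $\delta$. If $V$ is tangent to $S$ and $a\in\R$, Lemma \ref{lem_model} now gives
$$
\Ric(V+a\partial_y,V+a\partial_y)\ge\omega\Big[(c-C\delta)|V|^2-C\delta|V||a|+\frac{\delta}{2L}a^2\Big].
$$
This form is positive definite for small $\delta$.
\end{proof}

\section*{Failure of the splitting in dimension three}

We denote the minimal surface operator by
$$
\MM\vp=\diver\Big(\frac{\nabla\vp}{\sqrt{1+|\nabla\vp|^2}}\Big).
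$$

\begin{proof}[\textbf{Proof of Theorem \ref{teo_harm}}]
Fix $s\in[0,1)$, and let $N$ be $S\times\R$ with the metric
\begin{equation}\label{metric}
g=(b^2-s^2)\,\di y^2+b\,g_S,\qquad b=1+\delta\psi .
\end{equation}
This is the metric of Proposition \ref{prop_ric} with
$$
c_0=1-s^2,\qquad P_1=\delta\psi+\tfrac12\delta^2\psi^2,\qquad P_2=\delta\psi .
$$
By Lemma \ref{lem_model} the assumptions hold for small $\delta$, with $L$ independent of $\delta$. Hence $N\in\G_\alpha$. The volume density of $g$ with respect to $g_S+\di y^2$ is $b\sqrt{b^2-s^2}$.

If $s=0$, then $\nabla y=b^{-2}\partial_y$ and the density is $b^2$. So $\Delta y=0$ and $|\nabla y|=1/b$, which proves (i).

If $s>0$, let $\vp_0=sy$. Then $|\nabla\vp_0|^2=s^2/(b^2-s^2)$ is bounded, and
$$
\frac{\nabla\vp_0}{\sqrt{1+|\nabla\vp_0|^2}}=\frac{s}{b\sqrt{b^2-s^2}}\,\partial_y .
$$
Therefore
\begin{equation}\label{minimal}
\MM\vp_0=0,
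\end{equation}
which proves (ii).

Finally, let $\alpha=1$. Use Cartesian coordinates on $S$ and the coordinate $\sqrt{1-s^2}\,y$ on the line. Choosing first $\lambda$ and then $\delta$ small makes $g$ as close to $g_{\rm can}$ in $C^k(\R^3)$ as we wish.
\end{proof}

\begin{remark}\label{rem_dil}
If $\eps<1$, replacing $g$ with $\eps^{-2}g$ preserves the class $\G_\alpha$. After a dilation of the coordinates, it also preserves the closeness to $g_{\rm can}$.
\end{remark}

\section*{The conjecture of De Giorgi}

We first prove the positive result. The energy argument is that of \cite{AC,AAC}. To treat an arbitrary Killing field, we classify the limit profiles on a discrete quotient of $M$, whose volume we estimate as in \cite{And}.

\begin{proof}[\textbf{Proof of Theorem \ref{teo_pos}}]
Write $V(R)=\vol(B_R)$. By volume comparison, $V(2R)\le2^mV(R)$, and \eqref{cubic} holds when $m\le3$. Let $\Phi_\tau$ be the flow of $X$ and $u^\tau=u\circ\Phi_\tau$. By (B) and elliptic estimates, $u^\tau$ converges monotonically and in $C^2_{\rm loc}$ as $\tau\to\pm\infty$. The limits $u^\pm\in C^3(M)$ are stable solutions with bounded gradient, invariant under the flow.

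\smallskip
\noindent\textbf{Step 1: the quotient.} Since $u\circ\Phi_k\ge u\circ\Phi_1>u$ for $k\ge1$, the group $\{\Phi_k\}_{k\in\Z}$ acts freely. If the orbit of $o$ had an accumulation point, then $\Phi_{k_i}(o)\to o$ for some $k_i\ge1$, against the same inequality. Thus the action is properly discontinuous, and $\bar M=M/\Z$ is a complete manifold with $\Ric\ge0$.

Let $\mathcal D$ be the Dirichlet fundamental domain centered at $o$. The sets $\Phi_k(\mathcal D\cap B_R)$, for $0\le k\le R/\mathrm{dist}(o,\Phi_1(o))$, are disjoint and lie in $B_{2R}$. Hence
\begin{equation}\label{volquot}
\vol(B_R^{\bar M})\le CV(R)/R=o(R^2\log R).
\end{equation}

The functions $u^\pm$ descend to $\bar M$, and they are stable there. Indeed, by a partition of unity the lift of $\phi\in C^\infty_c(\bar M)$ can be written as $\sum_{k\in\Z}\xi\circ\Phi_k$, with $\xi\in C^\infty_c(M)$. Only finitely many of the numbers $Q(\xi,\xi\circ\Phi_j)$ are non-zero, so
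$$
Q^{\bar M}(\phi)=\sum_{j\in\Z}Q(\xi,\xi\circ\Phi_j)=\lim_{n\to\infty}\frac1n\,Q\Big(\sum_{k=1}^n\xi\circ\Phi_k\Big)\ge0 .
$$

\noindent\textbf{Step 2: the limit profiles.} Set $a^+=\sup u=\sup u^+$ and $a^-=\inf u=\inf u^-$. We claim that
\begin{equation}\label{profiles}
W(u^\pm)-W(a^\pm)=\tfrac12|\nabla u^\pm|^2,\qquad\int_{B_R}|\nabla u^\pm|^2\di x\le CV(R)/R .
\end{equation}
This is clear if $u^\pm$ is constant. Otherwise, (A) and \eqref{volquot} split $\bar M$. Lifting the splitting, $M=N'\times\R$ and $u^\pm=w(z)$, where $w$ is a bounded monotone solution of $w''=W'(w)$. The quantity $\frac12w'^2-W(w)$ is constant, and $w'$ tends to zero along sequences going to either end of $\R$. This gives the identity in \eqref{profiles}. The estimate follows from $\int_\R w'^2\le\|w'\|_\infty\,\mathrm{osc}\,w$ and $2R\,\vol(B_R^{N'})\le V(2R)$.

\smallskip
\noindent\textbf{Step 3: the energy.} The minimum of $W$ on $[a^-,a^+]$ is attained at an endpoint. If not, it is attained at an interior point $a$ with $W(a)<W(a^\pm)$, and we can modify $W$ outside $[a^-,a^+]$ so that $W\ge W(a)$ on $\R$. By (C), $\nabla u$ would then vanish on the non-empty set $\{u=a\}$, against monotonicity.

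Say that the minimum is at $a^+$, the other case being symmetric, and normalize $W(a^+)=0$. Let $0\le\zeta\le1$ be supported in $B_{2R}$ and equal to $1$ on $B_R$, with $|\nabla\zeta|\le2/R$. The equation gives
$$
\frac{\di}{\di\tau}\int_M\zeta\Big(\frac12|\nabla u^\tau|^2+W(u^\tau)\Big)\di x=-\int_M\partial_\tau u^\tau\,\langle\nabla\zeta,\nabla u^\tau\rangle\,\di x .
$$
We integrate over $\tau\in(0,+\infty)$ and use $\partial_\tau u^\tau>0$, $W(u)\ge0$ and \eqref{profiles}:
\begin{equation}\label{energy}
\frac12\int_{B_R}|\nabla u|^2\di x\le\int_{B_{2R}}|\nabla u^+|^2\di x+\|\nabla u\|_\infty(a^+-a^-)\int_M|\nabla\zeta|\,\di x\le C\,\frac{V(R)}R .
\end{equation}
By \eqref{cubic}, condition \eqref{growth} holds, and (A) concludes the proof.
\end{proof}

We now construct the counterexample. From here on, $W(u)=\frac14(1-u^2)^2$. Fix $S$ and $s\in(0,1)$. For small $\eps>0$, let $N$ carry the metric \eqref{metric} with $\delta=\eps$, and let $M=N\times\R$ carry $g+\di t^2$. Constants may depend on $S$ and $s$, but not on $\eps$.

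We build barriers for $\eps^2\Delta u=W'(u)$ around the graphs of
$$
\vp_0=sy,\qquad\vp_\pm=sy\mp\eps^{3/2}\psi .
$$
For $*\in\{0,+,-\}$ define
$$
A_*=(1+|\nabla\vp_*|^2)^{-1/2},\qquad E_*=-\langle\nabla\vp_*,\nabla A_*\rangle,\qquad d_*=\eps^{-1}A_*\,(t-\vp_*).
$$
Choose $\chi\in C^\infty(\R)$ with $\chi(0)=0$, $\chi'(0)=-1$ and $\chi(\tau)=1$ for $|\tau|\ge1$. Let
$$
\Theta(\tau)=-\tfrac12\tau^2q'(\tau),\qquad\eta=\eps^{11/4}\omega,
$$
and set
\begin{equation}\label{barriers}
U_0=q(d_0),\qquad U_\pm=q(d_\pm)+\eps E_\pm\Theta(d_\pm)\pm\eta\,\chi(d_\pm).
\end{equation}

\begin{proposition}\label{prop_barr}
For $\eps$ small enough, the following properties hold on the whole of $M$:
\begin{itemize}
\item[(i)] $\eps^2\Delta U_+<W'(U_+)$ and $\eps^2\Delta U_->W'(U_-)$;
\item[(ii)] $U_-<U_0<U_+$;
\item[(iii)] $U_\pm$ has the sign of $d_\pm$, and $\eps|\nabla U_\pm|=1/\sqrt2\mp\eta$ on $\{U_\pm=0\}$.
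\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1: the graphs.} We have
$$
|\nabla\vp_\pm|^2=\frac{(s\mp\eps^{3/2}\partial_y\psi)^2}{b^2-s^2}+\frac{\eps^3|\nabla^S\psi|^2_{g_S}}{b}.
$$
Thus $A_\pm$ is bounded away from zero, and \eqref{model} gives
\begin{equation}\label{AE}
\begin{array}{c}
|A_\pm-A_0|\le C\eps^{3/2}\psi/r,\qquad|\nabla A_\pm|+|E_\pm|\le C\eps\,\psi/r,\\[0.2cm]
|\Delta A_\pm|+|\nabla E_\pm|+|\Delta E_\pm|\le C\eps\,\omega .
\end{array}
\end{equation}
In terms of the product connection,
$$
\MM\vp=a^{ij}(b,\di\vp)\,\bar\nabla^2_{ij}\vp+e^i(b,\di\vp)\,\bar\nabla_ib
$$
with smooth coefficients. At $(b,\di\vp)=(1,s\,\di y)$, the second order part is $\sqrt{1-s^2}\,(\Delta_S+\partial_y^2)$. By \eqref{minimal} and $\bar\nabla^2y=0$, we have $e^i(b,s\,\di y)\bar\nabla_ib=0$. Therefore
$$
\MM\vp_\pm=\mp\eps^{3/2}\sqrt{1-s^2}\,(\Delta_S+\partial_y^2)\psi+O\big(\eps^{5/2}(|\bar\nabla^2\psi|+|\bar\nabla\psi|^2)\big),
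$$
and \eqref{model} yields
\begin{equation}\label{meancurv}
\pm\MM\vp_\pm\ge c\,\eps^{3/2}\omega .
\end{equation}

\noindent\textbf{Step 2: the differential inequalities.} We drop the subscript $\pm$. Let $\ell=\log A$, and let $\nu=A(\partial_t-\nabla\vp)$, a unit vector field. Then
$$
\nabla d=\eps^{-1}\nu+d\,\nabla\ell,\qquad\diver\,\nu=-\MM\vp,\qquad\langle\nu,\nabla\ell\rangle=E,
$$
whence
\begin{equation}\label{dist}
\begin{array}{rcl}
\eps^2|\nabla d|^2&=&1+2\eps Ed+\eps^2d^2|\nabla\ell|^2,\\[0.15cm]
\eps^2\Delta d&=&\eps(E-\MM\vp)+\eps^2d\,(|\nabla\ell|^2+\Delta\ell).
\end{array}
\end{equation}
The derivatives of $q$ decay exponentially, so by \eqref{AE}
\begin{equation}\label{first}
\eps^2\Delta q(d)-W'(q)=-\eps\,(\MM\vp)\,q'+\eps E\,(q'+2d\,q'')+O(\eps^3\omega).
\end{equation}
For a function $F$ on $N$ and a function $w$ on $\R$,
$$
\begin{array}{rcl}
\eps^2\Delta\big(Fw(d)\big)-Fw''&=&F\big[w''(\eps^2|\nabla d|^2-1)+\eps^2w'\Delta d\big]\\[0.15cm]
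&&+\,2\eps^2w'\langle\nabla F,\nabla d\rangle+\eps^2w\,\Delta F .
\end{array}
$$
By \eqref{AE}, \eqref{dist} and Lemma \ref{lem_model}, the right-hand side is $O(\eps^3\omega)$ for both $(F,w)=(\eps E,\Theta)$ and $(F,w)=(\eta,\chi)$. Moreover
$$
W'(U)=W'(q)+W''(q)(\eps E\Theta\pm\eta\chi)+O(\eps^4\omega).
$$
Since $q'''=W''(q)q'$, we have $\Theta''-W''(q)\Theta=-(q'+2\tau q'')$. This cancels the second term on the right of \eqref{first}, and we are left with
$$
\eps^2\Delta U_\pm-W'(U_\pm)=-\eps\,(\MM\vp_\pm)\,q'\pm\eta\big(\chi''-W''(q)\chi\big)+O(\eps^3\omega).
$$
Now $W''(q)=2-3\sqrt2\,q'$, so $\chi''-W''(q)\chi\le-1+Cq'$ on $\R$. Using \eqref{meancurv},
$$
\pm\big(\eps^2\Delta U_\pm-W'(U_\pm)\big)\le\omega\Big[\big(C\eps^{11/4}-c\,\eps^{5/2}\big)q'-\eps^{11/4}+C\eps^3\Big]<0 .
$$
This proves (i).

\smallskip
\noindent\textbf{Step 3: ordering and zero sets.} We show $U_+>U_0$; the other inequality is symmetric. Note that
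\begin{equation}\label{dplus}
d_\pm=\frac{A_\pm}{A_0}\,d_0\pm\eps^{1/2}A_\pm\psi .
\end{equation}
Where $d_0^2\le r/\eps$, \eqref{AE} gives $c\,\eps^{1/2}\psi\le d_+-d_0\le C\eps^{1/2}$. There,
$$
q(d_+)-q(d_0)\ge c\,\eps^{1/2}\psi\,q'(d_+),\qquad\eps E_+\Theta(d_+)+\eta\chi(d_+)\ge-C\eps\,\psi\,q'(d_+),
$$
so $U_+>U_0$. Where $d_0^2>r/\eps$, the functions $d_+$ and $d_0$ have the same sign, and $|d_+|\ge|d_0|/2\geq1$. There,
$$
U_+-U_0\ge\eta-Ce^{-|d_0|/2}\ge\eta-C(\eps/r)^3>0 .
$$
This proves (ii).

Finally, $|\Theta|+|\chi|\le C|q|$, so $U_\pm$ has the sign of $q(d_\pm)$. Where $d_\pm=0$ we have $\nabla U_\pm=(q'(0)\pm\eta\chi'(0))\nabla d_\pm$ and $\eps|\nabla d_\pm|=1$. This proves (iii).
\end{proof}

From now on, $M$ carries the dilated product metric $\eps^{-2}(g+\di t^2)$, see Remark \ref{rem_dil}. In this metric the factors $\eps^2$ in (i) and $\eps$ in (iii) disappear. To treat Theorems \ref{teo_neg} and \ref{teo_epi} together, let $\iota\in\{-1,0\}$ and consider
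$$
J(v)=\int\Big(\frac12|\nabla v|^2+W(v)\,1_{\{v>\iota\}}\Big)\di x,\qquad v\ge\iota .
$$
For $\iota=-1$ this is the Allen--Cahn energy, and the constraint can be removed by truncation. For $\iota=0$ it is a functional of Alt--Caffarelli type. The next proposition is proved in the Appendix.

\begin{proposition}\label{prop_min}
Let $D\Subset N$ be a smooth domain and $Z=D\times(-T,T)$, with $T$ large. There is $v:Z\to[\iota,1]$ which minimizes $J$ on $Z$ with respect to its own boundary values, is non-decreasing in $t$, and satisfies
\begin{equation}\label{trap}
U_-\le v\le\max\{U_+,\iota\}.
\end{equation}
\end{proposition}

\begin{proof}[\textbf{Proof of Theorem \ref{teo_neg}}]
Apply Proposition \ref{prop_min} with $\iota=-1$ on cylinders exhausting $M$. The minimizers solve the Allen--Cahn equation, so a subsequence converges in $C^2_{\rm loc}$. The limit $u$ is a smooth minimizing solution, with
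$$
|u|\le1,\qquad\partial_tu\ge0,\qquad U_-\le u\le U_+ .
$$
By the barriers, $u$ is not constant in $t$. The strong maximum principle then gives $|u|<1$ and $\partial_tu>0$.

The limit $u^+$ as $t\to+\infty$ solves the equation on $N$, and $1-\eta\le u^+\le1$. Since $\eta$ vanishes at infinity, if $u^+\not\equiv1$ it has a minimum with value in $(0,1)$. At that point $\Delta u^+=W'(u^+)<0$, which is impossible. So $u^+\equiv1$, and similarly $u^-\equiv-1$. The energy bound follows as in \eqref{energy}.

Each level set of $u$ is therefore a smooth entire graph $\{t=\vp\}$. If it were totally geodesic, then $\nabla\di\vp=0$ on $N$. Hence $\Ric(\nabla\vp,\nabla\vp)=0$, and $\vp$ would be constant. On the other hand, at fixed $t$ the barriers show that $u\to\mp1$ as $y\to\pm\infty$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If $\min\{m,\kappa\}\le3$, use Theorem \ref{teo_pos}. Otherwise, take $N$ and $u$ from Theorem \ref{teo_neg} with $\alpha=\min\{1,\kappa-3\}$, and extend $u$ trivially to $N\times\R\times\mathbb T^{m-4}$.
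\end{proof}

\section*{Overdetermined problems}

We need two standard results on the one-phase problem. We state them for minimizers $v$ of $J$, with $\iota=0$ and $0\le v\le1$, in a coordinate ball $\mathbb B_2$ on which the metric is uniformly close to the Euclidean one in $C^2$.
\begin{itemize}
\item[(D)] The function $v$ is Lipschitz on $\mathbb B_1$ with a uniform bound. It solves $\Delta v=W'(v)$ on $\{v>0\}$, and it satisfies $|\nabla v|^2=2W(0)$ on the free boundary in the viscosity sense. See \cite{AltC}, and \cite{DEST} for variable coefficients. The viscosity condition also follows by applying the two comparison inequalities of the Appendix to local barriers.
\item[(E)] There are $\bar\eps,\beta>0$ with the following property. Suppose that the origin is a free boundary point and that, in $\mathbb B_1$,
$$
\{x_m\le-\bar\eps\}\subset\{v=0\}\subset\{x_m\le\bar\eps\}.
$$
Then in $\mathbb B_{1/2}$ the free boundary is a $C^{1,\beta}$ graph, and $v$ is $C^{1,\beta}$ up to it, with uniform bounds \cite{DeS,DFS}. For a smooth metric, both are then smooth, by the hodograph transform \cite{KN}.
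\end{itemize}

\begin{proof}[\textbf{Proof of Theorem \ref{teo_epi}}]
Apply Proposition \ref{prop_min} with $\iota=0$ on cylinders $Z_j$ exhausting $M$, and let $v_j$ be the minimizers. By \eqref{trap} and Proposition \ref{prop_barr}(iii),
\begin{equation}\label{sandwich}
\{t>\vp_-\}\subset\{v_j>0\}\subset\{t>\vp_+\}\qquad\text{in }Z_j .
\end{equation}

Let $x_0$ be a free boundary point of $v_j$ at distance larger than $2$ from $\partial Z_j$. The metrics \eqref{metric} have uniformly bounded geometry. So, in normal coordinates on $B_2(x_0)$, the dilated metric tends to the Euclidean one in $C^2$ as $\eps\to0$, uniformly in $x_0$. By \eqref{dplus} and \eqref{sandwich}, $|d_0(x_0)|\le C\eps^{1/2}$. On $B_2(x_0)$ the function $d_0$ has gradient of length $1+O(\eps)$ and Hessian $O(\eps)$. After a rotation,
$$
d_\pm=x_4+O(\eps^{1/2})\qquad\text{on }B_2(x_0).
$$
Thus (E) applies if $\eps$ is small, independently of $j$ and $x_0$. We interpolate between the uniform $C^{1,\beta}$ bound and the flatness $O(\eps^{1/2})$. This shows that the normal to the free boundary is uniformly close to the normal to the graph of $\vp_0$. The vertical component of the latter is $A_0\ge\sqrt{1-s^2}$.

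Since $v_j$ is monotone in $t$, its positivity set is therefore, away from $\partial Z_j$, the epigraph of a function with uniformly bounded gradient and uniform local $C^{1,\beta}$ bounds. Along a subsequence, these functions and the $v_j$ converge. We obtain a globally Lipschitz epigraph $\Omega=\{t>\vp\}$, with $\vp_+\le\vp\le\vp_-$, and a solution $u\in C^{1,\beta}_{\rm loc}(\overline\Omega)$ of the equation with
$$
0\le u\le1,\quad\partial_tu\ge0\quad\text{on }\Omega,\qquad u=0,\quad|\nabla u|=1/\sqrt2\quad\text{on }\partial\Omega .
$$
Both $\vp$ and $u$ are smooth. The strong maximum principle gives $0<u<1$ and $\partial_tu>0$ on $\Omega$.

Finally, $\vp-sy$ is bounded, so $\vp$ is not constant. As in the proof of Theorem \ref{teo_neg}, $\Ric^N>0$ then prevents its graph from being totally geodesic.
\end{proof}

For Theorem \ref{teo_bern} we use Proposition \ref{prop_ric} with two functions that agree on $\{y\ge0\}$ and vanish on $\{y=0\}$. A strictly superharmonic function that tends to zero at infinity is positive. So the two functions have to be continued to $\{y<0\}$ in different ways.

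\begin{proof}[\textbf{Proof of Theorem \ref{teo_bern}}]
Take $\alpha=1$, so that $\gamma=1/3$. We identify $S\times\R$ with $\R^3=\{(x,y)\}$, where $\rho=|x|$. Here $D$ and $\Delta_x$ denote Euclidean derivatives. Define
$$
\Psi=\int_1^\infty\frac{\tau^{-\gamma}\,\di\tau}{\sqrt{\rho^2+y^2+\tau^2}},\qquad H=\int_1^\infty\frac{\tau^{-\gamma}\,\di\tau}{\sqrt{\rho^2+(y+\tau)^2}},
$$
the first on $\R^3$ and the second on $\{y\ge-1/2\}$. Their derivatives of order $k\ge0$ are bounded by
$$
C_k\int_1^\infty\tau^{-\gamma}(r+\tau)^{-1-k}\,\di\tau\le C_k'\,r^{-\gamma-k}.
$$
The function $H$ is harmonic for the Euclidean metric. It equals $\Psi$ on $\{y=0\}$ and is smaller than $\Psi$ on $\{y>0\}$. Moreover, restricting the integral below to $r\le\tau\le2r$,
\begin{equation}\label{Psi}
-(\Delta_x+\partial_y^2)\Psi=3\int_1^\infty\frac{\tau^{2-\gamma}\,\di\tau}{(\rho^2+y^2+\tau^2)^{5/2}}\ge c\,\omega .
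\end{equation}

We extend $H|_{\{y\ge0\}}$ by higher order reflections. Let $c_1,\dots,c_5$ solve the Vandermonde system $\sum_jc_j(-j)^n=1$, for $n=-2,\dots,2$. Set $H_1=H_2=H$ for $y\ge0$, and
$$
H_1(x,y)=\sum_{j=1}^5c_jH(x,-jy),\qquad H_2(x,y)=\sum_{j=1}^5\frac{c_j}{j^2}H(x,-jy)\qquad\text{for }y<0 .
$$
Both functions agree with $H$ to second order on $\{y=0\}$, and
$$
\Delta_xH_1+\partial_y^2H_2=0\qquad\text{on }\R^3 .
$$
To make them smooth, let $\zeta\in C_c^\infty((-1,1))$ equal $1$ near $0$, and add $\zeta(y/\sigma)(H-H_i)$ to $H_i$, where $\sigma\le1/2$. Since
$$
|D^k(H-H_i)|\le C|y|^{3-k}r^{-3-\gamma}\qquad\text{for }k\le2,\ |y|\le\tfrac12,
$$
the added term and its first two derivatives are bounded by $C\sigma\omega$. Fix $\sigma$ small, and let $\psi_i=\Psi-H_i$ with the modified $H_i$. These functions are smooth and radial in $x$, and all their derivatives are bounded. They satisfy
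$$
|D^k\psi_i|\le Cr^{-\gamma-k}\quad(k\le2),\qquad-\Delta_x\psi_1-\partial_y^2\psi_2\ge\tfrac c2\,\omega .
$$

For a function $F$ which is radial in $x$, we have $|\bar\nabla^2F|\le|D^2F|$ and
$$
|\Delta_SF-\Delta_xF|=(1-\mu)\,|\partial_\rho F|/\rho\le\lambda|D^2F|.
$$
The functions $\psi_i$ do not depend on $\lambda$. So for small $\lambda$ we have $-\Delta_S\psi_1-\partial_y^2\psi_2\ge\frac c4\,\omega$. Fix such a $\lambda$. By Proposition \ref{prop_ric}, for small $\delta$ the metric
$$
g=(1+\delta\psi_1)^2\,\di y^2+(1+\delta\psi_2)\,g_S
$$
defines some $N\in\G_1$. It is as close to $g_{\rm can}$ as we wish if $\lambda$ and $\delta$ are small.

Let $\Omega=\{y>0\}$ and $u=y$. On $\overline\Omega$ we have $\psi_1=\psi_2$, so $\Delta u=0$ as in Theorem \ref{teo_harm}(i). Moreover $|\nabla u|=(1+\delta\psi_1)^{-1}$, which equals $1$ on $\partial\Omega$ and is smaller than $1$ on $\Omega$.

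On $\partial\Omega$ we have $|\nabla\di u(n,n)|=\delta|\partial_y\psi_1|\le C\delta r^{-1-\gamma}$, and $r^{-1-\gamma}\in L^2(\R^2)$. The metric $g$ is uniformly equivalent to the Euclidean one. The H\"older and trace Sobolev inequalities therefore give
$$
\int_{\partial\Omega}|\nabla\di u(n,n)|\,\phi^2\le C\delta\|\phi\|^2_{L^4(\partial\Omega)}\le C'\delta\int_\Omega|\nabla\phi|^2 .
$$
For small $\delta$ this is \eqref{stabbern}.
\end{proof}

\section*{Appendix: monotone minimizers between the barriers}

\begin{proof}[Proof of Proposition \ref{prop_min}]
We write $w^\tau(x,t)=w(x,t+\tau)$. On $\overline D\times\R$ the functions $U_+-U_0$ and $U_0-U_-$ are positive, and they tend to $\eta$ as $|t|\to\infty$. So they are bounded below by some $2\theta_0>0$. The function
$$
\bar U=\max\big\{-1,\min\{1,(1+\theta_0)U_0\}\big\}
$$
is non-decreasing in $t$ and satisfies $U_-<\bar U<U_+$ on $\overline D\times\R$. For $T$ large, it equals $\pm1$ where $\pm t\ge T$.

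\smallskip
\noindent\textbf{Step 1: existence and monotonicity.} By the direct method, $J$ has minimizers on $Z$ with boundary values $\max\{\bar U,\iota\}$. They take values in $[\iota,1]$, by truncation. Choose a minimizer $v$ with least integral, and extend it to $D\times\R$ by $1$ above $Z$ and by $\iota$ below.

For $\tau>0$, the function $\min\{v,v^\tau\}$ is a competitor for $v$, and $\max\{v,v^\tau\}$ is a competitor for $v^\tau$ on the translated cylinder. Their energies add up to $J(v)+J(v^\tau)$, so $\min\{v,v^\tau\}$ is a minimizer. By the choice of $v$, we get $v\le v^\tau$.

\smallskip
\noindent\textbf{Step 2: the upper bound.} Let $I$ be the set of $\tau\ge0$ such that $v\le\max\{U_+^\tau,\iota\}$ on $Z$. It is closed. It contains all large $\tau$, since then $U_+^\tau>1$ on $\overline Z$. We show that it is open in $[0,+\infty)$, so that $0\in I$.

Let $\tau\ge0$ be close to a point of $I$, and set
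$$
U=U_+^\tau,\qquad\phi=(v-\max\{U,\iota\})_+ .
$$
Then $\|\phi\|_\infty$ is as small as we wish. Also $\phi\in H^1_0(Z)$, because $\bar U\le\bar U^\tau<U$. By Proposition \ref{prop_barr} there are $\theta>0$ and $\Lambda<\sqrt{2W(0)}$, locally uniform in $\tau$, such that
$$
W'(U)-\Delta U\ge\theta\quad\text{on }\overline Z,\qquad|\nabla U|\le\Lambda\quad\text{on }\overline Z\cap\{U=0\}.
$$
Suppose that $\iota=0$. Expanding the energy and integrating by parts on $\{U>0\}$,
$$
J(v)-J(v-\phi)\ge\int_{\{U>0\}}(\theta-C\phi)\phi-\Lambda\int_{\{U=0\}}\phi+\int_{\{U<0<\phi\}}\Big(\frac12|\nabla\phi|^2+W(\phi)\Big).
$$
Extend the unit normal of $\{U=0\}$ to a smooth field of length at most one. The divergence theorem then gives $\int_{\{U=0\}}\phi\le\int_{\{U<0\}}(|\nabla\phi|+C\phi)$. Hence
$$
0\ge J(v)-J(v-\phi)\ge\int_{\{U>0\}}(\theta-C\phi)\phi+\int_{\{U<0<\phi\}}\Big(W(\phi)-\frac{\Lambda^2}2-C\phi\Big).
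$$
Since $\|\phi\|_\infty$ is small, this forces $\phi=0$. If $\iota=-1$, then $U>\iota$ everywhere. The same computation gives $0\ge\int_Z(\theta-C\phi)\phi$, and again $\phi=0$.

\smallskip
\noindent\textbf{Step 3: the lower bound.} We argue in the same way with $U=U_-^{-\tau}$, which is smaller than $-1$ on $\overline Z$ for large $\tau$. Now $\phi=(U-v)_+\in H^1_0(Z)$ is small, and $\Delta U-W'(U)\ge\theta$. Since $\nabla\phi=\nabla U$ almost everywhere on $\{v=\iota<U\}$,
$$
0\ge J(v)-J(v+\phi)\ge\int_Z(\theta-C\phi)\phi+\int_{\{v=\iota<U\}}\Big(\frac12|\nabla U|^2-W(\iota)\Big).
$$
The last integrand is non-negative. For $\iota=-1$ this is because $W(-1)=0$. For $\iota=0$, we have $0<U\le\|\phi\|_\infty$ on the domain of integration, and $|\nabla U|^2>2W(0)$ near $\overline Z\cap\{U=0\}$. Hence $\phi=0$, and \eqref{trap} follows.
\end{proof}

\end{document}
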